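\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage[colorlinks, citecolor=blue, linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheor{}{}
\end{document}

The complete paper follows; the fragment above should be disregarded.

```latex
\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage[colorlinks, citecolor=blue, linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theoalph}{Theorem}
\newtheorem{coralph}[theoalph]{Corollary}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\numberwithin{equation}{section}

\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\diam}{\mathrm{diam}}
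\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Birational actions of lattices in products of trees]{Birational actions of lattices in products of trees: the simple groups of Burger and Mozes embed in no Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the finitely presented simple groups of Burger and Mozes have no nontrivial action by birational maps, in any dimension and in any characteristic. More generally, let $\Gamma$ be a cocompact lattice in a product of trees such that, in the closure of each projection, the elements fixing a half-tree generate a cocompact subgroup. Then the image of any birational action of $\Gamma$ is residually finite. This follows from an isoperimetric inequality: in every infinite Schreier graph of $\Gamma$, a set of $N$ vertices has at least $N^{1-o(1)}$ boundary edges.
\end{abstract}

\maketitle

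\section{Introduction}

Let $X$ be an irreducible variety over an algebraically closed field $\Bbbk$. Finitely generated subgroups of $\Aut(X)$ are residually finite (\cite{BassLubotzky}), so none of them is infinite and simple. For the group $\Bir(X)$ of birational self-maps less is known. It is sofic, and its finitely generated subgroups have solvable word problem (\cite{Cornulier:sofic}), but they need not be linear (\cite{Cornulier:nonlin}); we refer to \cite{Cantat} for a survey. When $X$ is a surface, Urech showed that every finitely generated simple subgroup of $\Bir(X)$ is finite (\cite{Urech}). It is an open question whether a Cremona group $\Bir(\mathbb{P}^n_\Bbbk)$, $n\geq 3$, can contain an infinite finitely generated simple group.

In arbitrary dimension the available obstructions come from fixed point and spectral gap properties. Cantat and Xie deal with Kazhdan groups, and more generally with groups having Property $(\tau^\infty)$, a uniform expansion property for Schreier graphs (\cite{CantatXie}). Birational actions of groups with Property FW, the fixed point property on CAT(0) cube complexes, are regularizable (\cite{CantatCornulier, Cornulier:FW, LonjouUrech}). On surfaces, Zhao treats all irreducible higher rank lattices of semisimple Lie groups without appealing to Property FW (\cite{Zhao}).

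The groups constructed by Burger and Mozes in \cite{BurgerMozes2} are a natural test for the question above. They are infinite, simple, finitely presented and torsion-free, and they act freely and cocompactly on a product of two trees. Hence they have solvable word problem and no distorted element, and they have neither Property (T) nor Property FW. We settle the question for these groups:

\begin{theoalph}\label{thm:BM}
Let $\Gamma$ be one of the simple groups of Burger and Mozes, and let $X$ be an irreducible variety of any dimension over any algebraically closed field. Every homomorphism $\Gamma\to\Bir(X)$ is trivial. In particular $\Gamma$ embeds in no Cremona group, over any field.
\end{theoalph}

Theorem \ref{thm:BM} is a special case of a statement on a class of lattices. Let $T_1$, $\ldots$, $T_\ell$, $\ell\geq 2$, be locally finite trees whose vertices have degree at least $3$. A subgroup $\Gamma$ of $\Aut(T_1)\times\ldots\times\Aut(T_\ell)$ is a \textbf{\textit{cocompact lattice}} if it acts on the vertices of $T_1\times\ldots\times T_\ell$ with finite stabilizers and finitely many orbits. Denote by $G_i$ the closure of the projection of $\Gamma$ to $\Aut(T_i)$, and by $G_i^\dagger$ the subgroup generated by the elements of $G_i$ that fix some half-tree pointwise. We say that $\Gamma$ is \textbf{\textit{flexible}} if, for every $i$, the group $G_i^\dagger$ has finitely many orbits on the vertices of $T_i$. The groups of Burger and Mozes are flexible (\emph{see} \S\ref{subsec:def}).

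\begin{theoalph}\label{thm:rf}
Let $\Gamma$ be a flexible cocompact lattice, and let $X$ be an irreducible variety over an algebraically closed field. The image of any homomorphism $\Gamma\to\Bir(X)$ is residually finite.
\end{theoalph}

The passage from expansion to birational actions, through points over finite fields, is that of Cantat and Xie (\cite{CantatXie}). Uniform expansion is more than this argument requires, and our main work is to establish a weaker inequality which is still sufficient. Fix a finite symmetric generating set $S$ of $\Gamma$. If $F$ is a finite subset of a $\Gamma$-set, put
\[
|\partial F|=\sum_{\gamma\in S}|\gamma F\smallsetminus F|.
\]

\begin{theoalph}\label{thm:isop}
Let $\Gamma$ be a flexible cocompact lattice. There exist $c$, $C>0$ such that, if $\Omega$ is a $\Gamma$-set without finite orbits and $F$ is a finite subset of $\Omega$, then
\[
|\partial F|\geq c\,|F|\,\exp\Big(-C\big(\log\log(|F|+2)\big)^2\Big).
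\]
\end{theoalph}

No factor is assumed to have Property (T), and none has it. For lattices in products, amenable actions on countable sets are studied in \cite{Cornulier:means}. Spectral gap and Stuck--Zimmer theorems without Property (T) have recently been obtained for semisimple Lie groups (\cite{BaderGelanderLevit, MachadoYifrach, StrongGap}); we do not use them.

Theorem \ref{thm:isop} also restricts actions of other kinds:

\begin{coralph}\label{cor:growth}
Every infinite connected Schreier graph of a flexible cocompact lattice grows faster than any polynomial. In particular the simple groups of Burger and Mozes have no nontrivial action by interval exchange transformations.
\end{coralph}

Let us stress that the question of the existence of an infinite finitely generated simple subgroup of $\Bir(\mathbb{P}^n_\Bbbk)$ remains open in general. Our proof also says nothing about lattices in products of trees that are not flexible.

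\subsubsection*{Organisation of the article}
In \S\ref{sec:lattices} we fix the notation, and bound the diameter of the groups induced on balls of a tree. The heart of the article is \S\ref{sec:orientations}. On a ball of radius $r$ these groups have diameter $\exp(O(r^2))$, whereas an acyclic orientation of a positive proportion of the edges has an orbit whose size is doubly exponential in $r$; as a consequence, a set that is almost invariant in all directions carries no almost invariant orientation. In \S\ref{sec:isop} we deduce Theorem \ref{thm:isop} by orienting edges along the gradients of suitable functions. Theorems \ref{thm:BM} and \ref{thm:rf}, and Corollary \ref{cor:growth}, are proved in \S\ref{sec:bir}.

\section{Lattices in products of trees}\label{sec:lattices}

\subsection{Some definitions}\label{subsec:def}

A \textbf{\textit{half-tree}} of a tree $T$ is one of the two components obtained by removing an open edge. An automorphism is \textbf{\textit{supported}} on the half-tree $\mathfrak{h}$ if it fixes every vertex outside $\mathfrak{h}$.

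Let us recall some facts from \cite[\S 3.2]{BurgerMozes1}. Given a $2$-transitive permutation group $\Phi$ of degree at least $3$, generated by its point stabilizers, the universal group $U(\Phi)$ consists of the automorphisms of a legally coloured regular tree whose local actions lie in $\Phi$. The subgroup $U(\Phi)^+$ generated by the pointwise stabilizers of edges is infinite, simple and edge-transitive. An element of $U(\Phi)$ that fixes an edge pointwise is the product of two elements of $U(\Phi)^+$ supported on half-trees.

It follows that a cocompact lattice is flexible as soon as each $G_i$ contains a group $U(\Phi_i)^+$. Since $U(\Phi_i)^+$ has no proper subgroup of finite index, this condition passes to finite index subgroups of the lattice. The \textbf{\textit{simple groups of Burger and Mozes}} are simple finite index subgroups of cocompact lattices in $U(\Phi_1)\times U(\Phi_2)$ with dense projections, where $\Phi_1$ and $\Phi_2$ are alternating groups of large degree (\cite[\S 6]{BurgerMozes2}). They are therefore flexible.

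\subsection{A result of Babai and Seress}

If $Q$ is a finite group, let $\diam\,Q$ be the largest diameter of its Cayley graphs, over all symmetric generating sets. The following bound comes from the arguments of \cite[\S 5]{BabaiSeress}; we include the proof.

\begin{lem}\label{lem:diam}
Let $Q$ be a group of automorphisms of a rooted tree of depth $r\geq 1$ whose degrees are at most $d$. Then $\diam\,Q\leq\exp(Cr^2)$, where $C$ depends only on $d$.
\end{lem}

\begin{proof}
Set $D(Q)=2\,\diam\,Q+1$. By Schreier's lemma a normal subgroup $H$ of $Q$ is generated by elements of length at most $D(Q/H)$. Hence
\begin{equation}\label{eq:ext}
D(Q)\leq D(H)\,D(Q/H).
\end{equation}

Let first $H=H_1\times\ldots\times H_n$ be a product of simple groups of order at most $b=d!$. We claim that $D(H)\leq(2n)^C$. By (\ref{eq:ext}) we can assume that the $H_i$ are all abelian, or all non-abelian. In the first case any generating set contains a generating subset with at most $n$ elements, each of order at most $b!$, and the claim follows. In the second case, for $i\neq j$ and $h\in H_i$, some word of length at most $b^2$ has coordinate $h$ in $H_i$ and $1$ in $H_j$. Suppose that each element of $H_i$ is the $i$-th coordinate of a word of length at most $l$ which is trivial on a set of coordinates $J$, and that the same holds for $J'$. Each element of $H_i$ is a product of at most $b$ commutators, so the same holds for $J\cup J'$ with length $4bl$. Therefore each element of the factor $H_i$ has length at most $b^2(4b)^{\lceil\log_2n\rceil}$, and the claim follows again.

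Let now $H$ be any subgroup of $\mathrm{Sym}(d)^n$. Choose a simple quotient of each nontrivial coordinate projection of $H$. The image of $H$ in the product of these quotients is a subdirect product of simple groups, hence is isomorphic to a direct product of at most $n$ of them. When $H$ is replaced by the kernel, each nontrivial coordinate projection decreases strictly. After at most $b$ steps we reach the trivial group, so $D(H)\leq(2n)^C$ by (\ref{eq:ext}).

Finally, filter $Q$ by the pointwise stabilizers of the balls around the root. The $j$-th quotient embeds in $\mathrm{Sym}(d)^{d^j}$, so $D(Q)\leq\prod_{j<r}(2d^j)^C$.
\end{proof}

\subsection{Horizontal and vertical differences}\label{subsec:calculus}

Let $\Gamma$ be a flexible cocompact lattice. We single out the first factor: put $T=T_1$, $G=G_1$, and let $V$ be the set of vertices of $T$. Let $W$ be the set of vertices of $T_2\times\ldots\times T_\ell$; we write $y\sim y'$ for adjacency in the $1$-skeleton of this product. The stabilizer $\Gamma_x$ of $x\in V$ acts on $W$ with finite stabilizers and finitely many orbits, so it is finitely generated. Likewise the stabilizer $\Gamma_y$ of $y\in W$ acts properly and cocompactly on $T$. In this subsection and in \S\S\ref{sec:orientations}--\ref{sec:isop}, the letters $c$ and $C$ denote positive constants that depend only on the lattice and on $S$; they may change from line to line.

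We equip $V$ with a graph structure which is not that of $T$. Given $r_0>0$, write $x\sim x'$ if $0<\mathrm{dist}_T(x,x')\leq r_0$ and if $x'=sx$ for some $s\in G$ supported on a half-tree. This relation is symmetric and $G$-invariant.

\begin{lem}\label{lem:graph}
If $r_0$ is large enough, the connected components of $(V,\sim)$ are the orbits of $G^\dagger$.
\end{lem}

\begin{proof}
As $G^\dagger$ has finitely many orbits, there is an integer $a$ such that every vertex is within distance $a$ of every orbit. Two vertices of the same orbit are thus joined by a sequence in this orbit with steps of length at most $2a+1$. Modulo $G$ there are only finitely many such steps. By definition of $G^\dagger$, each of them is realized by a path of $(V,\sim)$ when $r_0$ is large.
\end{proof}

We fix such an $r_0$. Let $\Omega$ be a $\Gamma$-set, and let
\[
Z=\Gamma\backslash(V\times W\times\Omega).
\]
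Functions on $Z$ are identified with $\Gamma$-invariant functions $u(x,y,\omega)$. A subset $A$ of $Z$ is a family of sets $A_{x,y}\subset\Omega$ such that $\gamma A_{x,y}=A_{\gamma x,\gamma y}$. Let $m$ be the measure on $Z$ giving the mass $|\Gamma_{x,y,\omega}|^{-1}\in[c,1]$ to the orbit of $(x,y,\omega)$. Integrals, the scalar product, and the $L^2$-norm $\Vert\cdot\Vert$ refer to $m$. If $\mathcal{R}$ is a set of representatives of the finitely many $\Gamma$-orbits in $V\times W$, then
\[
\int u=\sum_{(x,y)\in\mathcal{R}}\frac{1}{|\Gamma_{x,y}|}\sum_{\omega\in\Omega}u(x,y,\omega).
\]
In particular, if $u\geq 0$, then
\begin{equation}\label{eq:local}
\sum_{\omega\in\Omega}u(x,y,\omega)\leq C\int u\qquad\forall\,(x,y)\in V\times W.
\end{equation}
We will freely use the \textbf{\textit{mass transport identity}}: if $a(x,x',y,\omega)\geq 0$ is $\Gamma$-invariant, then
\[
\int\sum_{x'}a(x,x',y,\omega)=\int\sum_{x'}a(x',x,y,\omega).
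\]
Indeed both sides are the sum of the values of $a$ over the orbits of quadruples, weighted by the inverse of the order of the stabilizer. The same holds in the variable $y$.

Let $d$ be at least twice the maximal degree of the graphs $(V,\sim)$ and $(W,\sim)$. Omitting the variable $\omega$, define the horizontal and vertical Laplacians
\[
\Delta u(x,y)=\frac1d\sum_{x'\sim x}\big(u(x,y)-u(x',y)\big),\qquad
\Delta' u(x,y)=\frac1d\sum_{y'\sim y}\big(u(x,y)-u(x,y')\big).
\]
Then $M=1-\Delta$ and $M'=1-\Delta'$ are commuting self-adjoint Markov operators with spectrum in $[0,1]$, and they preserve integrals. The operator $M$ gives weight at least $1/d$ to $x$ and to each of its neighbours. We also set
\[
\nabla u(x,y)=\sum_{x'\sim x}|u(x,y)-u(x',y)|,\qquad \nabla' u(x,y)=\sum_{y'\sim y}|u(x,y)-u(x,y')|,
\]
\[
\square u(x,y)=\sum_{x'\sim x}\,\sum_{y'\sim y}|u(x,y)-u(x',y)-u(x,y')+u(x',y')|.
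\]
For finitely supported $u$, mass transport gives
\begin{equation}\label{eq:energy}
\Vert\nabla u\Vert^2\asymp\langle\Delta u,u\rangle,\qquad
\Vert\nabla' u\Vert^2\asymp\langle\Delta' u,u\rangle,\qquad
\Vert\square u\Vert^2\asymp\langle\Delta\Delta' u,u\rangle,
\end{equation}
where $\asymp$ means equality up to a factor between $c$ and $C$. It also gives
\begin{equation}\label{eq:contract}
\int\nabla'(Mu)\leq\int\nabla'u,\qquad\qquad\int\square u\leq C\int\nabla'u.
\end{equation}

\section{Almost invariant orientations}\label{sec:orientations}

An \textbf{\textit{orientation}} is a $\Gamma$-invariant set $O$ of quadruples $(x,x',y,\omega)$ with $x\sim x'$ such that, for every $(y,\omega)$, the directed graph
\[
O(y,\omega)=\big\{(x,x')\,\big\vert\,(x,x',y,\omega)\in O\big\}
\]
has no closed directed walk. Some edges may be left unoriented. The \textbf{\textit{defect}} of $O$ is
\[
\delta(O)=\int\sum_{x'\sim x}\,\sum_{y'\sim y}\big|\one_O(x,x',y,\omega)-\one_O(x,x',y',\omega)\big|.
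\]
We say that a finite family of orientations $(O_j)$ \textbf{\textit{covers}} a subset $A$ of $Z$ if, whenever $\omega\in A_{x,y}$, the vertex $x$ is an endpoint of an edge of some $O_j(y,\omega)$.

\begin{pro}\label{pro:key}
There is a constant $C$ with the following property. Let $A$ be a finite subset of $Z$ covered by a finite family of orientations $(O_j)$, and let $k\geq 1$ be an integer such that $2^k\geq C\log(2+m(A))$. Then
\[
m(A)\leq Ck\int\nabla\one_A+e^{Ck^2}\Big(\int\nabla'\one_A+\sum_j\delta(O_j)\Big).
\]
\end{pro}

\begin{proof}
We can assume that $A$ is not empty.

\smallskip

\emph{Step 1: many disjoint half-trees.} There are finitely many $\Gamma$-orbits of triples $(u,u',o)\in V\times V\times W$ with $u\sim u'$. Since $(O_j)$ covers $A$, for some triple in a fixed set of representatives the set
\[
B=\big\{\omega\in A_{u,o}\,\big\vert\,(u,u')\text{ or }(u',u)\text{ belongs to some }O_j(o,\omega)\big\}
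\]
satisfies $|B|\geq c\,m(A)$. The choices of the next paragraph depend only on this triple.

Take $s\in G$, supported on a half-tree $\mathfrak{h}$, such that $su=u'$; note that $u$ and $u'$ lie in $\mathfrak{h}$. Take a vertex $v\notin\mathfrak{h}$ in the $G^\dagger$-orbit of $u$. The stabilizer of this orbit in $\Gamma_o$ has finite index in $\Gamma_o$, so it acts properly and cocompactly on $T$. The pairs of endpoints of its hyperbolic elements are therefore dense in $\partial T\times\partial T$. Choose two of its hyperbolic elements with distinct attracting ends in $\mathfrak{h}$, and repelling ends outside $\mathfrak{h}$. Taking large powers, we get elements $a$, $b$ of this stabilizer such that $a\mathfrak{h}$ and $b\mathfrak{h}$ are disjoint and contained in $\mathfrak{h}$.

Let $\mathcal{W}$ be the set of the $2^k$ positive words of length $k$ in $a$ and $b$. The half-trees $\gamma\mathfrak{h}$, $\gamma\in\mathcal{W}$, are pairwise disjoint and contained in $\mathfrak{h}$. The element $s_\gamma=\gamma s\gamma^{-1}$ of $G$ is supported on $\gamma\mathfrak{h}$, so it fixes $v$. By Lemma \ref{lem:graph} and the triangle inequality, $\gamma u$ and $\gamma u'$ are joined to $v$ by paths of length at most $Ck$ in $(V,\sim)$. Hence all these vertices lie in a ball $\mathcal{B}$ of $T$ with center $v$ and radius at most $Ck$.

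Set $P=A_{v,o}$. By (\ref{eq:local}) we have $|P|\leq C\,m(A)$. Since $\gamma B\subset A_{\gamma u,o}$, the same inequality applied along a path from $\gamma u$ to $v$ gives
\[
|\gamma B\smallsetminus P|\leq Ck\int\nabla\one_A\qquad\forall\,\gamma\in\mathcal{W}.
\]
If the right-hand side is at least $|B|/2$, the proposition holds. Otherwise
\[
\sum_{\gamma\in\mathcal{W}}|\gamma B\cap P|\geq c\,2^k\,m(A).
\]
A point belongs to at most $2^k$ of the sets $\gamma B$, and $|P|\leq C\,m(A)$. So there is a subset $P'$ of $P$, with $|P'|\geq c\,m(A)$, each point of which belongs to at least $c\,2^k$ of the sets $\gamma B$.

\smallskip

\emph{Step 2: large orbits.} For $\omega\in\Omega$, let the \textbf{\textit{pattern}} $\pi(\omega)$ be the family, indexed by $j$, of the restrictions of the directed graphs $O_j(o,\omega)$ to $\mathcal{B}$. Let $Q$ be the group of permutations of $\mathcal{B}$ induced by the stabilizer $G_v$. It acts on the set of all families of directed graphs on $\mathcal{B}$.

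If $\omega\in\gamma B$, then $s_\gamma$ does not preserve the restriction of $\pi(\omega)$ to $\gamma\mathfrak{h}\cap\mathcal{B}$. Indeed some $O_j(o,\omega)$ contains an edge between $\gamma u$ and $\gamma u'=s_\gamma(\gamma u)$, and the images of this edge under the powers of $s_\gamma$ form a closed directed walk. The other elements $s_{\gamma'}$ act trivially on $\gamma\mathfrak{h}$. Hence the products $\prod_{\gamma\in I}s_\gamma$, where $I$ runs over the subsets of $\{\gamma\in\mathcal{W}\,\vert\,\omega\in\gamma B\}$, send $\pi(\omega)$ to pairwise distinct families. If the constant in the assumption on $k$ is large enough, we get
\begin{equation}\label{eq:largeorbit}
|Q\cdot\pi(\omega)|\geq 2^{c\,2^k}\geq 2|P|\qquad\forall\,\omega\in P'.
\end{equation}

\smallskip

\emph{Step 3: the distribution of patterns is almost invariant.} Let $\nu$ be the image under $\pi$ of the counting measure of $P$, and set
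\[
\eta=\int\nabla'\one_A+\sum_j\delta(O_j).
\]
The projection of $\Gamma$ is dense in $G$, and $G_v$ is open, so $\Gamma_v$ maps onto $Q$. Let $\lambda$ belong to a fixed finite symmetric generating set of $\Gamma_v$; the distance from $o$ to $\lambda o$ is then bounded. Since $\lambda P=A_{v,\lambda o}$, inequality (\ref{eq:local}) shows that $P$ and $\lambda P$ differ by at most $C\eta$ points. The family $\lambda\pi(\omega)$ is the restriction to $\mathcal{B}$ of the graphs $O_j(\lambda o,\lambda\omega)$, while $\pi(\lambda\omega)$ is the restriction of the graphs $O_j(o,\lambda\omega)$. By (\ref{eq:local}) again, they differ for at most $C|\mathcal{B}|\eta$ points $\omega$. Therefore
\[
\Vert\lambda_*\nu-\nu\Vert_{\ell^1}\leq e^{Ck}\eta.
\]
By Lemma \ref{lem:diam} every element of $Q$ is a product of at most $e^{Ck^2}$ such generators. The average $\overline{\nu}$ of $\nu$ under $Q$ thus satisfies
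\[
\Vert\overline{\nu}-\nu\Vert_{\ell^1}\leq e^{Ck^2}\eta.
\]
Now $\overline{\nu}$ is $Q$-invariant, of total mass $|P|$. If $\omega\in P'$, then (\ref{eq:largeorbit}) gives $\overline{\nu}(\pi(\omega))\leq\frac12\leq\frac12\nu(\pi(\omega))$. It follows that $\Vert\overline{\nu}-\nu\Vert_{\ell^1}\geq|P'|/2\geq c\,m(A)$, which ends the proof.
\end{proof}

\section{The isoperimetric inequality}\label{sec:isop}

This section is devoted to the proof of Theorem \ref{thm:isop}.

\subsection{First reductions}

Both $|F|$ and $|\partial F|$ are sums over the orbits, and the exponential factor in Theorem \ref{thm:isop} decreases with $|F|$. So we can assume that $\Omega$ is a single infinite orbit.

Call \textbf{\textit{$i$-stabilizer}} the stabilizer in $\Gamma$ of a vertex of $\prod_{j\neq i}T_j$. For a given $i$ these subgroups are commensurable with each other, and permuted by conjugation. Hence their orbits in $\Omega$ are either all finite, or all infinite. Suppose that they are finite for every $i$. An $i$-stabilizer has finitely many orbits on the vertices of $T_i$; so, if we let the coordinate $x_i$ of a point $(x_1,\ldots,x_\ell,\omega)$ vary, we obtain only finitely many points of $Z$. As $\Omega$ is transitive, we reach the whole of $Z$ by letting $x_1$, $\ldots$, $x_\ell$ vary one after the other. Then $Z$ is finite, and so is $\Omega$: contradiction.

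After renumbering the factors we can thus assume that \emph{the groups $\Gamma_y$, $y\in W$, have only infinite orbits in $\Omega$}.

\begin{lem}\label{lem:sup}
If $u\geq 0$ is a finitely supported function on $Z$, then $\sup u\leq C\int\nabla u$.
\end{lem}

\begin{proof}
Fix $(x,y,\omega)$. If $\gamma$ belongs to the finite index subgroup of $\Gamma_y$ that preserves the component of $x$ in $(V,\sim)$, then a horizontal path joins $(x,y,\omega)$ to $(\gamma^{-1}x,y,\omega)$. The latter has the same image in $Z$ as $(x,y,\gamma\omega)$, and these images are infinite in number. So there is a horizontal path, injective in $Z$, from $(x,y,\omega)$ to a zero of $u$. It remains to add up the differences of $u$ along this path.
\end{proof}

Set
\[
N=|F|,\qquad L=\log N,\qquad\varepsilon=\exp\big(-C_0(\log L)^2\big),
\]
where $C_0\geq 1$ will be chosen later; \emph{the constants $c$ and $C$ below do not depend on $C_0$}. We assume that $|\partial F|\leq\varepsilon N$, and we look for a contradiction when $N$ is large. This will prove the theorem, since $|\partial F|\geq 1$ whenever $F$ is not empty.

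\subsection{A function with small mixed differences}

Let $\varphi$ be the characteristic function of the image of $\mathcal{R}\times F$ in $Z$. For fixed $(x,y)$, the set $\{\omega\,\vert\,\varphi(x,y,\omega)=1\}$ is the union of the sets $\gamma F$, where $\gamma$ runs over a non-empty finite subset of $\Gamma$ that does not depend on $F$. Therefore
\[
cN\leq\int\varphi=\Vert\varphi\Vert^2\leq CN,\qquad\qquad\langle(\Delta+\Delta')\varphi,\varphi\rangle\leq C\varepsilon N.
\]
Put $\tau=\lfloor\varepsilon^{-1/2}\rfloor$. The next lemma is a quantitative form of the principle behind Shalom's splitting theorem (\cite{Shalom}): because the two Laplacians commute, the horizontal gradient of a slowly varying function is almost invariant vertically.

\begin{lem}\label{lem:f}
For $N$ large, there is a finitely supported function $f\colon Z\to[0,1]$ with $\int f\leq CN$ such that the function
\[
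g(x,y,\omega)=\max_{x'\sim x}|f(x,y,\omega)-f(x',y,\omega)|
\]
satisfies
\[
\Vert g\Vert^2\geq N^{-3}\qquad\text{and}\qquad\Vert\Delta f\Vert^2+\Vert\square f\Vert^2\leq\frac{CL}{\tau}\,\Vert g\Vert^2.
\]
\end{lem}

\begin{proof}
For $t\geq 1$ set $f_t=M^t(M')^\tau\varphi$. This function is finitely supported, takes its values in $[0,1]$, and has the same integral as $\varphi$. Since $(1-\xi)\xi^t\leq 1/t$ on $[0,1]$, the spectral theorem gives
\begin{equation}\label{eq:spectral}
\langle\Delta f_t,f_t\rangle\leq\frac{CN}{t},\qquad\Vert\Delta f_t\Vert^2\leq\frac{CN}{t^2},\qquad\langle\Delta\Delta'f_t,f_t\rangle\leq\frac{CN}{t\tau}.
\end{equation}
On the one hand, for $N$ large,
\[
\Vert f_\tau\Vert^2\geq\Vert\varphi\Vert^2-2\tau\langle(\Delta+\Delta')\varphi,\varphi\rangle\geq\tfrac12\Vert\varphi\Vert^2.
\]
On the other hand Lemma \ref{lem:sup} gives $\sup f_t^2\leq C\Vert f_t\Vert\,\Vert\nabla f_t\Vert\leq CN/\sqrt{t}$. So, for $t\geq N^3$ and $N$ large,
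\[
\Vert f_t\Vert^2\leq\sup f_t\cdot\int\varphi\leq\tfrac14\Vert\varphi\Vert^2.
\]
There are at most $CL$ integers of the form $2^j\tau$, $j\geq 0$, that are smaller than $N^3$. One of them, say $t$, thus satisfies
\[
\frac{cN}{L}\leq\Vert f_t\Vert^2-\Vert f_{2t}\Vert^2=\langle(1-M^{2t})f_t,f_t\rangle\leq 2t\langle\Delta f_t,f_t\rangle.
\]
Take $f=f_t$. By (\ref{eq:energy}) we have $\Vert g\Vert^2\geq cN/(tL)\geq N^{-3}$ for $N$ large. The last assertion follows from (\ref{eq:energy}) and (\ref{eq:spectral}), because $t\geq\tau$ and $N/t\leq CL\Vert g\Vert^2$.
\end{proof}

\subsection{The energy leaves the region where $f$ is not small}

Set
\[
h=\max(g^2-N^{-10},0),\qquad D=\{f>N^{-5}\},\qquad R=\lceil L^2\rceil.
\]
Note that $0\leq h\leq 1$. Since $g\leq 1$ and $\int g\leq C\int f\leq CN$, we have
\begin{equation}\label{eq:sizes}
m(\mathrm{supp}\,h)\leq CN^{11},\qquad m(D)\leq CN^6,\qquad\int(g^2-h)+\int_{Z\smallsetminus D}f^2\leq CN^{-4}\leq\frac{C}{N}\Vert g\Vert^2.
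\end{equation}

\begin{pro}\label{pro:escape}
If $C_0$ is large enough, then for $N$ large
\[
\int_DM^Rh\leq CL^{-10}\,\Vert g\Vert^2.
\]
\end{pro}

\begin{proof}
We show that the level sets of the functions $M^rh$ expand horizontally, and we conclude by an argument of Cheeger--Nash type. For $0\leq r\leq R$ put
\[
h_r=M^rh,\qquad\kappa=\frac1L,\qquad I_r=\int h_r^{1+\kappa},\qquad k=\lceil 3\log_2L\rceil.
\]

\smallskip

\emph{Step 1: covering the level sets.} For $\alpha\in(0,1)$ consider the $R+1$ orientations defined by the conditions
\[
O_\alpha\colon\ f(x,y,\omega)-f(x',y,\omega)>\sqrt{\alpha/2},
\]
\[
O_{\alpha,i}\colon\ h_i(x,y,\omega)-h_i(x',y,\omega)>\frac{\alpha}{2R}\qquad(0\leq i<R).
\]
They cover $\{h_r>\alpha\}$ for every $r\leq R$. Indeed, at a point where none of them orients an incident edge, one has $h_0\leq g^2\leq\alpha/2$, and $|h_{i+1}-h_i|=|\Delta h_i|\leq\alpha/(2R)$ for all $i<R$; so $h_r\leq\alpha$ at this point.

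Let us estimate their defects. Put $\theta=\Vert g\Vert\,\Vert\square f\Vert$. For $y'\sim y$ we have $|g(x,y,\omega)-g(x,y',\omega)|\leq\square f(x,y,\omega)$. The Cauchy--Schwarz inequality and (\ref{eq:contract}) then give
\[
\int\nabla'h_i\leq\int\nabla'h\leq\int\nabla'(g^2)\leq C\theta,
\qquad\qquad
\int_0^1\delta(O_{\alpha,i})\,\mathrm{d}\alpha\leq 2R\int\square h_i\leq CR\,\theta.
\]
Given real numbers $\xi$ and $\xi'$, the set of $\alpha>0$ such that exactly one of them exceeds $\sqrt{\alpha/2}$ has length at most $2(|\xi|+|\xi'|)\,|\xi-\xi'|$. Hence, by Cauchy--Schwarz again,
\[
\int_0^1\delta(O_\alpha)\,\mathrm{d}\alpha\leq C\theta.
\]

By (\ref{eq:sizes}) the support of $h_r$ has measure at most $C^RN^{11}\leq\exp(CL^2)$, whereas $2^k\geq L^3$. So, for $N$ large, Proposition \ref{pro:key} applies to all the sets $\{h_r>\alpha\}$. Let us integrate its conclusion over $\alpha\in(0,1)$ with respect to $(1+\kappa)\alpha^\kappa\,\mathrm{d}\alpha$. We use the coarea formula, and in the vertical terms we bound the density by $2$. This yields
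\begin{equation}\label{eq:cheeger}
I_r\leq Ck\int\nabla\big(h_r^{1+\kappa}\big)+e^{Ck^2}R^2\theta.
\end{equation}
According to Lemma \ref{lem:f} we have $\theta\leq C\sqrt{L/\tau}\,\Vert g\Vert^2$. Moreover $k\leq C\log L$, and $\tau\geq\frac12\exp\big(\frac{C_0}{2}(\log L)^2\big)$. We now fix $C_0$ so large that, for $N$ large, the last term of (\ref{eq:cheeger}) is at most
\[
E=L^{-10}\Vert g\Vert^2.
\]

\smallskip

\emph{Step 2: decay.} Write $u=h_r$, and let $u^*(x,y,\omega)$ be the maximum of $u(\cdot,y,\omega)$ over $x$ and its neighbours. On $(0,u^*]$ the second derivative of $\xi\mapsto\xi^{1+\kappa}$ is at least $\kappa(u^*)^{\kappa-1}$, and its first derivative is at most $2(u^*)^\kappa$. The weights of $M$ being at least $1/d$, at any point where $u^*>0$ we get
\[
M(u^{1+\kappa})-(Mu)^{1+\kappa}\geq c\,\kappa\,(u^*)^{\kappa-1}(\nabla u)^2,\qquad\qquad\nabla(u^{1+\kappa})\leq 2(u^*)^\kappa\,\nabla u.
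\]
Where $u^*=0$, both left-hand sides vanish. Since $\int(u^*)^{1+\kappa}\leq CI_r$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:dissipation}
\Big(\int\nabla\big(h_r^{1+\kappa}\big)\Big)^2\leq CL\,I_r\,(I_r-I_{r+1})\qquad(0\leq r<R).
\end{equation}
The sequence $(I_r)$ is non-increasing. If $I_R\geq 2E$, then (\ref{eq:cheeger}) and (\ref{eq:dissipation}) imply that $I_r\leq Ck^2L\,(I_r-I_{r+1})$ for all $r<R$. As $I_0\leq\Vert g\Vert^2$, in all cases
\[
I_R\leq 2E+\exp\Big(-\frac{cR}{k^2L}\Big)\Vert g\Vert^2\leq 3E
\]
for $N$ large.

Finally, $h_R\leq e^{10}h_R^{1+\kappa}$ wherever $h_R\geq N^{-10}$. Using (\ref{eq:sizes}) and Lemma \ref{lem:f} we obtain
\[
\int_Dh_R\leq e^{10}I_R+N^{-10}m(D)\leq CL^{-10}\Vert g\Vert^2.\qedhere
\]
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:isop}}

The function $f$ is almost harmonic horizontally, so it is small at the points from which the horizontal random walk leaves $D$. By Proposition \ref{pro:escape} these points carry almost all of the energy of $f$, and this will be the contradiction. Set
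\[
K=M^{R-1},\qquad q=K\one_D,\qquad U=\{q\leq L^{-3}\},\qquad U'=\{Mq\leq L^{-3}/d\}.
\]
Since $M$ is self-adjoint, $\int h\cdot Mq=\int_DM^Rh$. Proposition \ref{pro:escape} and (\ref{eq:sizes}) thus give
\begin{equation}\label{eq:outside}
\int_{Z\smallsetminus U'}g^2\leq dL^3\int h\cdot Mq+\int(g^2-h)\leq CL^{-7}\Vert g\Vert^2.
\end{equation}
A point of $U'$ and all its horizontal neighbours belong to $U$. As $f\geq 0$, the value of $g$ at a point is at most the maximum of $f$ over this point and its horizontal neighbours. Therefore
\begin{equation}\label{eq:inside}
\int_{U'}g^2\leq C\int_Uf^2.
\end{equation}

For $z\in Z$ we have the identity
\[
\big(1-q(z)\big)f(z)=(f-Kf)(z)+K\big((f-f(z))\one_D\big)(z)+K\big(f\one_{Z\smallsetminus D}\big)(z).
\]
By Cauchy--Schwarz, the square of the middle term is at most $q(z)w(z)$, where $w(z)=K\big((f-f(z))^2\big)(z)$. Furthermore
\[
\int w=2\langle(1-K)f,f\rangle\leq 2R\langle\Delta f,f\rangle\leq CR\,\Vert g\Vert^2,\qquad\qquad\Vert f-Kf\Vert\leq R\,\Vert\Delta f\Vert.
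\]
On $U$ one has $q\leq L^{-3}\leq\frac12$. Lemma \ref{lem:f} and (\ref{eq:sizes}) then imply
\[
\int_Uf^2\leq C\Big(\frac{R^2L}{\tau}+\frac{R}{L^3}+\frac1N\Big)\Vert g\Vert^2\leq\frac{C}{L}\,\Vert g\Vert^2
\]
for $N$ large. Together with (\ref{eq:outside}) and (\ref{eq:inside}), this gives $\Vert g\Vert^2\leq CL^{-1}\Vert g\Vert^2$. Since $g\neq 0$, this is impossible for $N$ large. \qed

\section{Birational actions}\label{sec:bir}

We only need the following consequence of Theorem \ref{thm:isop}: for every $\beta\in(0,1)$ there is $c_\beta>0$ such that
\begin{equation}\label{eq:power}
|\partial F|\geq c_\beta|F|^{1-\beta}
\end{equation}
for all finite subsets $F$ of $\Gamma$-sets without finite orbits.

\subsection{Residual finiteness of the image}

Reduction to a finite field and counting of rational points are used here as in \cite{Cornulier:sofic, CantatXie}.

\begin{proof}[Proof of Theorem \ref{thm:rf}]
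Let $\rho\colon\Gamma\to\Bir(X)$ be a homomorphism, and let $\gamma_0\in\Gamma$ be such that $\rho(\gamma_0)\neq\mathrm{id}$. We look for an action of $\rho(\Gamma)$ on a finite set in which $\rho(\gamma_0)$ acts nontrivially. We can assume that $X$ is affine of dimension $n\geq 1$, and that $\gamma_0$ belongs to $S$. For each $\gamma\in S$ choose a dense affine open subset $U_\gamma$ of $X$ on which $\rho(\gamma)$ is an open immersion into $X$. Shrinking $U_{\gamma_0}$, we can assume that $a\circ\rho(\gamma_0)-a$ is invertible on $U_{\gamma_0}$ for some regular function $a$ on $X$.

All these data are defined over a finitely generated subring $\mathcal{A}$ of the ground field. After inverting an element of $\mathcal{A}$ we can assume that
\begin{itemize}
\item the model $X_\mathcal{A}\to\mathrm{Spec}\,\mathcal{A}$ is flat, with geometrically integral fibers of dimension $n$;
\item the models of the $U_\gamma$ meet every fiber, and the maps $\rho(\gamma)$ are open immersions on them.
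\end{itemize}
Let $X_0$ be the fiber over a closed point; it is defined over a finite field $\mathbb{F}_{q_0}$. The maps $\rho(\gamma)$, $\gamma\in S$, fix the generic point of $X_0$. So the group $\rho(\Gamma)$, which acts on the function field of $X_\mathcal{A}$, preserves the local ring of this point and acts on its residue field. We get in this way a homomorphism $\rho(\Gamma)\to\Bir(X_0)$.

Let $q$ be a power of $q_0$. The group $\rho(\Gamma)$ acts on the field $\mathbb{F}_q(X_0)$, hence on the set $\Omega$ of its subrings. Let $F\subset\Omega$ be the set of the local rings of the points of $X_0(\mathbb{F}_q)$; distinct points have distinct local rings. If $\gamma\in S$ and $x\in U_\gamma(\mathbb{F}_q)$, then $\gamma$ sends the local ring of $x$ to that of $\rho(\gamma)(x)$. When $q$ tends to infinity, the Lang--Weil estimates (\cite{LangWeil}) give
\[
|X_0(\mathbb{F}_q)|=(1+o(1))\,q^n,\qquad\qquad|(X_0\smallsetminus U_\gamma)(\mathbb{F}_q)|=O(q^{n-1}).
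\]
Hence $|\partial F|=O(q^{n-1})$. Moreover $\gamma_0$ fixes only $O(q^{n-1})$ elements of $F$, because it has no fixed point in $U_{\gamma_0}$.

Let $F_\infty$ be the set of the elements of $F$ whose $\Gamma$-orbit is infinite. We have $|\partial F_\infty|\leq|\partial F|$. Inequality (\ref{eq:power}) with $\beta=1/(2n)$ shows that
\[
|F_\infty|=O\big(q^{(n-1)/(1-\beta)}\big)=o(q^n).
\]
For $q$ large, some element of $F$ thus has a finite orbit and is moved by $\gamma_0$. The action of $\rho(\Gamma)$ on this orbit is the one we were looking for.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BM}]
The group $\Gamma$ is flexible (\S\ref{subsec:def}). A nontrivial homomorphism $\Gamma\to\Bir(X)$ would be injective, and by Theorem \ref{thm:rf} the infinite simple group $\Gamma$ would be residually finite, which is absurd. For the last assertion, note that the Cremona group over a field embeds in the Cremona group over its algebraic closure.
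\end{proof}

The same proof applies to any simple flexible cocompact lattice.

\subsection{Growth of Schreier graphs}

\begin{proof}[Proof of Corollary \ref{cor:growth}]
Let $b(r)$ be the cardinality of the ball of radius $r$ around a vertex of an infinite connected Schreier graph. Applying (\ref{eq:power}) to this ball we get
\[
|S|\,\big(b(r+1)-b(r)\big)\geq c_\beta\,b(r)^{1-\beta}.
\]
So $b(r)^\beta$ grows at least linearly, for every $\beta\in(0,1)$.

A finite set of interval exchange transformations involves only finitely many translations. The Schreier graphs of the orbits of the group it generates therefore have polynomial growth. If a simple group of Burger and Mozes acts by interval exchange transformations, all its orbits are thus finite, and hence reduced to points.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BabaiSeress}
L. Babai and \'A. Seress, \emph{On the diameter of permutation groups}, European J. Combin. \textbf{13} (1992), 231--243.

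\bibitem{BaderGelanderLevit}
U. Bader, T. Gelander and A. Levit, \emph{Spectral gap for products and a strong normal subgroup theorem}, preprint, 2024.

\bibitem{BassLubotzky}
H. Bass and A. Lubotzky, \emph{Automorphisms of groups and of schemes of finite type}, Israel J. Math. \textbf{44} (1983), 1--22.

\bibitem{BurgerMozes1}
M. Burger and S. Mozes, \emph{Groups acting on trees: from local to global structure}, Publ. Math. IH\'ES \textbf{92} (2000), 113--150.

\bibitem{BurgerMozes2}
M. Burger and S. Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES \textbf{92} (2000), 151--194.

\bibitem{Cantat}
S. Cantat, \emph{The Cremona group}, Proc. Sympos. Pure Math. \textbf{97.1}, Amer. Math. Soc., 2018.

\bibitem{CantatCornulier}
S. Cantat and Y. Cornulier, \emph{Commensurating actions of birational groups and groups of pseudo-automorphisms}, J. \'Ec. polytech. Math. \textbf{6} (2019), 767--809.

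\bibitem{CantatXie}
S. Cantat and J. Xie, \emph{Algebraic actions of discrete groups: the $p$-adic method}, Acta Math. \textbf{220} (2018), 239--295.

\bibitem{Cornulier:sofic}
Y. Cornulier, \emph{Sofic profile and computability of Cremona groups}, Michigan Math. J. \textbf{62} (2013), 823--841.

\bibitem{Cornulier:means}
Y. Cornulier, \emph{Irreducible lattices, invariant means, and commensurating actions}, Math. Z. \textbf{279} (2015), 1--26.

\bibitem{Cornulier:nonlin}
Y. Cornulier, \emph{Nonlinearity of some subgroups of the planar Cremona group}, arXiv:1701.00275.

\bibitem{Cornulier:FW}
Y. Cornulier, \emph{Regularization of birational actions of FW groups}, Confluentes Math. \textbf{12} (2020).

\bibitem{LangWeil}
S. Lang and A. Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. \textbf{76} (1954), 819--827.

\bibitem{LonjouUrech}
A. Lonjou and C. Urech, \emph{Actions of Cremona groups on CAT(0) cube complexes}, Duke Math. J. \textbf{170} (2021), 3703--3743.

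\bibitem{MachadoYifrach}
S. Machado and Y. Yifrach, \emph{Local spectral gap and the Stuck--Zimmer conjecture}, arXiv:2609.39424.

\bibitem{Shalom}
Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000), 1--54.

\bibitem{Urech}
C. Urech, \emph{Simple groups of birational transformations in dimension two}, Comment. Math. Helv. \textbf{95} (2020), 211--246.

\bibitem{Zhao}
S. Zhao, \emph{On cube and Cremona rigidity for higher-rank lattices}, arXiv:2607.07940.

\bibitem{StrongGap}
\emph{On the strong spectral gap conjecture}, preprint, arXiv:2612.46985.

\end{thebibliography}

\end{document}
```
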